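\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\inprod}[1]{\langle #1\rangle}
\newcommand{\kn}[1]{\|#1\|_{(k)}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\polylog}{polylog}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Superlinear Lower Bounds for Computing\\ Dimensionality Reducing Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The sparsity lower bounds of Nelson and Nguyen constrain one way of applying a
Johnson-Lindenstrauss (JL) matrix or a matrix with the restricted isometry
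property (RIP), namely multiplication entry by entry. We prove superlinear lower
bounds for linear circuits of arbitrary depth. They hold whichever JL or RIP
matrix the algorithm designer chooses.

First, suppose a circuit of size $S$, with arbitrary coefficients, computes an
$m\times n$ RIP matrix of order $k$ with $m\le n/4$, and amplifies the variance
of rounding errors by a factor $\nu$. We show $S(1+\nu)=\Omega(n\log^2k)$. The
subsampled Hadamard transform attains this bound for $k=n^{\Omega(1)}$. In
particular, among algorithms as accurate as the fast Fourier transform, the
$O(n\log n)$ running time of fast JL transforms is optimal for polynomial target
dimensions.

Second, we assume nothing about accuracy and only that the coefficients are
bounded. Then every RIP matrix of order $\Omega(n)$ with $m\le n/4$ needs size
$\Omega(n\log\log n)$, so in this model the JL lemma has no linear-time solution
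covering all parameters. The same bound holds for Kashin embeddings and for the
\emph{unitary} Fourier transform, where Morgenstern's determinant bound of 1973
gives nothing.

Finally, neither bound can be replaced by an unconditional $n\cdot f(k)$ with
$f\to\infty$. For every fixed $\eps$ and polynomially many points, we give a JL
transform of optimal dimension with only $(2+o(1))n$ gates.
\end{abstract}

\section{Introduction}

How many arithmetic operations does it take to reduce the dimension of a vector?
Nelson and Nguyen \cite{NN13} essentially settled this for the algorithm that
multiplies by the embedding matrix one entry at a time, by proving that the
matrix has many non-zero entries per column. But a dense matrix can be cheap to
apply. Fast embeddings of dense vectors are built from the fast Fourier transform
(FFT) and its relatives, about which sparsity bounds are silent. These bounds
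leave open that dimensionality reduction is always possible in linear time. The
analogous statement for error-correcting codes is true \cite{Spi96}.

We study the question in the standard model for computing linear maps.

\begin{definition}
A \emph{linear circuit} is a directed acyclic graph with $n$ \emph{inputs} of
in-degree zero. Every other node is a \emph{gate}, of in-degree one or two. Each
wire $e=(u,v)$ has a real or complex coefficient $c_e$, and the value of a gate
$v$ is $\sum_{e=(u,v)}c_e\cdot(\text{value of }u)$. The \emph{outputs} are $m$
distinct gates $o_1,\dots,o_m$ without outgoing wires. The circuit computes a map
$x\mapsto Ax$, and its \emph{size} $S$ is its number of nodes.
\end{definition}

Depth, fan-out and working space are unrestricted. The model contains products
of any number of sparse matrices, the FFT, and products of plane rotations. We
describe our three main results in Sections~\ref{sec:jl-intro},
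\ref{sec:rip-intro} and~\ref{sec:fourier-intro}.

\subsection{Johnson-Lindenstrauss}\label{sec:jl-intro}

Call $A\in\R^{m\times n}$ an \emph{$\eps$-JL matrix} for $P\subset\R^n$ if
$\|Ax-Ay\|_2^2=(1\pm\eps)\|x-y\|_2^2$ for all $x,y\in P$. Every set of $N$ points
has one with $m=O(\eps^{-2}\log N)$ \cite{JL84}, and the optimal number of rows is
now known up to a constant factor \cite{LN17,Jai26}. Column sparsity
$O(\eps^{-1}\log N)$ is achievable \cite{KN14} and is close to necessary
\cite{NN13,HKLNS23}.

For dense inputs, Ailon and Chazelle \cite{AC09} introduced embeddings based on
the Hadamard transform. Ailon and Liberty \cite{AL09} obtained time $O(n\log m)$
for $m\le n^{1/2-\gamma}$, and larger $m$ can be handled with polylogarithmically
more rows \cite{KW11}. Kac's walk gives another family of $O(n\log n)$-time
embeddings \cite{JPSSS22}.

The closest lower bound that we know is due to Fandina, H{\o}gsgaard and Larsen
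\cite{FHL23}. It is at most of order $m\log m$. It applies to algorithms with
bounded coefficients that first compute a large multiple of the embedding and
then scale it down, and it disappears for an algorithm that keeps its values
normalized.

Our first result trades size against numerical accuracy. Multiplying one
coefficient $c_e$ by $1+\xi$ changes the computed matrix from $A$ to $A+\xi M_e$,
where $M_e$ has rank at most one. Write $\kn{M}$ for the maximum of $\|Mx\|_2$
over unit vectors $x$ with at most $k$ non-zero entries.

\begin{definition}
The \emph{noise gain} $\nu$ of a circuit, and its $k$-sparse variant
$\nu_k\le\nu$, are
\[
\nu=\frac{\sum_e\|M_e\|_F^2}{\|A\|_F^2},\qquad
\nu_k=\frac{\sum_e\kn{M_e}^2}{\|A\|_F^2}.
\]
\end{definition}

If every wire suffers an independent, centered relative error of variance
$\sigma^2$, then to first order $\nu\sigma^2$ is the relative mean square error of
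the output on an isotropic random input. The FFT has $\nu=\Theta(\log n)$.

\paragraph{Our Contribution I:} Let $n^2\le N\le 2^n$, $\eps\le1/12$ and
$m_*=\eps^{-2}\log N\ge\log^2n$. There is a set of at most $N$ points in $\R^n$
such that every circuit computing an $\eps$-JL matrix for it, with at most $n/4$
rows, satisfies
\[
S\cdot(1+\nu_k)=\Omega(n\log^2m_*),\qquad\text{where }
k=\Theta(\eps^{-1}\log N/\log n).
\]
Subsampled Hadamard embeddings have $S=O(n\log m_*)$ and $\nu_k=O(\log m_*)$. Thus
the bound is tight, and every algorithm that is as accurate as they are takes time
$\Omega(n\log m_*)$.

\bigskip

As in \cite{NN13}, the matrix is allowed to depend on the point set.

\subsection{Compressed sensing and bounded coefficients}\label{sec:rip-intro}

We say that $A$ is \emph{$k$-RIP} \cite{CT05} if
$\frac12\|x\|_2^2\le\|Ax\|_2^2\le\frac32\|x\|_2^2$ for every $k$-sparse $x$. Lower
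bounds for this distortion apply to all smaller ones. Multiplication by $A$ is
the encoding step of compressed sensing, and it is repeated in every round of an
iterative decoder. It is shown in \cite{NN13} that an RIP matrix with an optimal
number of rows is dense if $k<n/\polylog n$.

Contribution~I is deduced from the bound $S(1+\nu_k)=\Omega(n\log^2k)$ for
$k$-RIP matrices. This still permits a linear-size circuit that is somewhat less
accurate than the FFT. Our second result excludes such circuits, however
inaccurate, in the classical model where $|c_e|=O(1)$ for every wire \cite{Mor73}.

\paragraph{Our Contribution II:} Every bounded-coefficient circuit for a $k$-RIP
matrix with $m\le n/4$ rows has size $\Omega(k\log\log k)$. If the rows are
orthogonal and of equal length, the size is $\Omega(m\log\log k)$. Hence RIP of
order $\Omega(n)$ needs $\Omega(n\log\log n)$ operations. The same is true of JL
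for $2^{\Omega(n)}$ points, and of embeddings of $\ell_2^n$ into $\ell_1^{O(n)}$
with constant distortion \cite{Kas77}.

\bigskip

So Spielman's linear-time codes have no Euclidean counterpart in this model.

Contribution~I involves the noise gain, and Contribution~II is superlinear only
when $m$ is close to $n$. Some restriction of this kind is unavoidable. For every
fixed $\eps$ and $N=n^{O(1)}$ we construct a JL transform of optimal dimension
with bounded coefficients and $(2+o(1))n$ gates. The mailman algorithm \cite{LZ09}
is also linear in this regime, but its constant grows with $1/\eps$ and with
$\log N/\log n$.

\subsection{The unitary Fourier transform}\label{sec:fourier-intro}

Morgenstern \cite{Mor73} proved that the unnormalized Fourier matrix needs
bounded-coefficient circuits of size $\Omega(n\log n)$, because its determinant
has modulus $n^{n/2}$. The argument gives the same bound for $\sqrt n\,I$ and no
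bound for any unitary matrix. Ailon \cite{Ail13} drew attention to this gap. He
proved $\Omega(n\log n)$ for the unitary transform when the algorithm is a product
of $2\times2$ unitary gates, and later $\Omega(R^{-1}n\log n)$ when it is a
sequence of invertible steps all of whose partial products have condition number
at most $R$ \cite{Ail16}; see also \cite{Ail15}. Bounded coefficients do not imply
such a condition. It is now known that unrestricted circuits compute the Fourier
transform in $o(n\log n)$ operations \cite{Ope26}. For recent lower bounds on
Kronecker powers, see \cite{Tom26}.

\paragraph{Our Contribution III:} Every bounded-coefficient circuit for the
unitary Fourier or Hadamard matrix has size $\Omega(n\log\log n)$, even if it only
approximates that matrix to within $1/2$ in operator norm. The proof uses nothing
about the matrix except that it is unitary with small entries.

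\bigskip

We know of no earlier superlinear bound of this generality.

All three results come from one identity: the matrices $M_e$ form a flow from the
inputs to the outputs. In a graph of bounded degree few inputs are close to any
node, so this flow has to travel distance $\Omega(\log k)$. Testing a flow against
distances is the usual duality for multicommodity flow \cite{LR99}. It was applied
to circuits in \cite{AFKL19} by way of a conjecture on network coding, which we do
not need. Charging a gate the product of a forward and a backward norm is an idea
of Ailon \cite{Ail16}. For Contributions~II and~III we add that a small circuit
with bounded coefficients amplifies only a few directions strongly, as in
\cite{Mor73,Cha98}, and show that the flow survives the removal of those
directions.

\subsection{Organization}

Section~\ref{sec:flow} sets up the flow and the other common tools.
Section~\ref{sec:stable} proves Contribution~I, and Section~\ref{sec:bounded}
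proves Contributions~II and~III. The linear-size construction is in
Section~\ref{sec:upper}, and Section~\ref{sec:future} lists what remains open.

\section{Flows in Linear Circuits}\label{sec:flow}

We write $\|\cdot\|$ for the operator norm of a matrix and for the Euclidean norm
of a row or column vector, and $\inprod{P,Q}=\tr(P^*Q)$. For a column $p$ and a
row $q$ we have $|\inprod{P,pq}|\le\|P\|\|p\|\|q\|$ and $\kn{pq}=\|p\|\kn{q}$. Let
\[
\tau_k(A)=\min\bigl\{\|A-B\|_F^2 : B\text{ has at most $k$ non-zero entries in
each row and each column}\bigr\}.
\]
Our lower bounds are stated in terms of $\tau_k(A)$ and $\kn A$. The first two
lemmas control these quantities for RIP and JL matrices.

\begin{lemma}\label{lem:rip}
If $A\in\R^{m\times n}$ is $k$-RIP and $m\le n/4$, then
\[
\kn A^2\le3/2,\qquad\|A\|_F^2\le3n/2,\qquad\|A\|^2\le3n/k,\qquad\tau_k(A)\ge n/8 .
\]
\end{lemma}

\begin{proof}
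The first two bounds are immediate. Since $m<n$ and no non-zero $k$-sparse vector
is in the kernel, $k\le m$. Splitting the columns into $\lceil n/k\rceil$ groups of
size at most $k$ gives $\|A\|^2\le\frac32\lceil n/k\rceil\le3n/k$. Any $k$ entries
of one row have squares summing to at most $\kn A^2$. Hence
$\tau_k(A)\ge\|A\|_F^2-3m/2\ge n/2-3n/8$.
\end{proof}

The next lemma is the standard net argument \cite{BDDW08}.

\begin{lemma}\label{lem:jl}
For $1\le j\le n$ there is a set $P\subset\R^n$ with $|P|\le(28n/j)^j$ such that,
for $\eps\le1/12$, every $\eps$-JL matrix for $P$ is $k$-RIP with
$k=j\lfloor1/(12\eps)\rfloor$.
\end{lemma}

\begin{proof}
For each $J\subseteq[n]$ of size $j$ take a $1/4$-net of the unit sphere of $\R^J$
with at most $9^j$ points. Let $P$ consist of these nets and the origin, so that
$|P|\le10^j\binom nj\le(28n/j)^j$. If $A$ is $\eps$-JL for $P$, polarization gives
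$|x^T(A^TA-I)y|\le3\eps$ for all $x,y\in P$. The norm of a matrix is at most twice
the maximum of its bilinear form over a pair of $1/4$-nets. So every $j\times j$
submatrix of $A^TA-I$ has norm at most $6\eps$. A principal submatrix of order at
most $qj$ splits into $q\times q$ blocks of side at most $j$, and has norm at most
$6\eps q$. Take $q=\lfloor1/(12\eps)\rfloor$.
\end{proof}

Now fix a circuit computing $A$, and identify its inputs with $[n]$. For a node
$v$, let $f_v$ be the row vector such that $v$ has value $f_vx$. Let $b_v$ be the
column vector by which the output changes if $1$ is added to the value of $v$.
With $\mathbf e_i$ denoting a standard basis vector,
\begin{align*}
f_i&=\mathbf e_i^T\text{ at an input,}&
f_v&=\textstyle\sum_{e=(u,v)}c_ef_u\text{ elsewhere,}\\
b_{o_j}&=\mathbf e_j\text{ at an output,}&
b_u&=\textstyle\sum_{e=(u,v)}c_eb_v\text{ elsewhere.}
\end{align*}
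Moreover $b_i=A\mathbf e_i$, $f_{o_j}=\mathbf e_j^TA$, and $M_e=c_eb_vf_u$ for
$e=(u,v)$.

\begin{lemma}\label{lem:flow}
For any $m\times n$ matrices $\Phi_v$ indexed by the nodes,
\begin{equation}\label{eq:flow}
\sum_{i=1}^n\inprod{\Phi_i,A\mathbf e_i\mathbf e_i^T}
-\sum_{j=1}^m\inprod{\Phi_{o_j},\mathbf e_j\mathbf e_j^TA}
=\sum_{e=(u,v)}\inprod{\Phi_u-\Phi_v,M_e}.
\end{equation}
\end{lemma}

\begin{proof}
By the recursion for $f$, the matrix $b_vf_v$ equals $A\mathbf e_i\mathbf e_i^T$ if
$v$ is the input $i$, and otherwise equals the sum of $M_e$ over the wires entering
$v$. By the recursion for $b$, it equals $\mathbf e_j\mathbf e_j^TA$ if $v=o_j$, and
otherwise equals the sum of $M_e$ over the wires leaving $v$. Evaluate
$\sum_v\inprod{\Phi_v,b_vf_v}$ in these two ways.
\end{proof}

Call a circuit \emph{narrow} if every node has at most two outgoing wires. For a
narrow circuit we choose the matrices $\Phi_v$ as follows.

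\begin{lemma}\label{lem:potential}
Let $k\ge5$, $r=\lfloor\log_5k\rfloor$ and $D=\kn A$. For every narrow circuit
computing $A$ there are matrices $\Phi_v$ such that:
\begin{enumerate}
\item[(a)] the left side of \eqref{eq:flow} is real and at least $r\,\tau_k(A)$;
\item[(b)] $\|\Phi_v\|\le rD$ for every node $v$;
\item[(c)] for every wire $(u,v)$, the matrix $\Phi_u-\Phi_v$ has norm at most $D$
and at most $k$ non-zero columns.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d$ be the distance in the underlying undirected graph. All degrees are at
most $4$, so a ball of radius $r$ has at most $5^r\le k$ nodes. Set
$\Phi_v=A\Delta_v$, where $\Delta_v$ is the $n\times n$ diagonal matrix with entries
\[
(\Delta_v)_{ii}=\max\{r-d(v,i),0\}.
\]
This matrix has at most $k$ non-zero entries, each at most $r$, which gives (b).
For a wire $(u,v)$, the entries of $\Delta_u-\Delta_v$ lie in $[-1,1]$ and vanish
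outside the ball of radius $r$ about $u$, which gives (c). The left side of
\eqref{eq:flow} equals
\[
\sum_{i,j}|A_{ji}|^2\bigl(r-\max\{r-d(o_j,i),0\}\bigr)
=\sum_{i,j}|A_{ji}|^2\min\{r,d(o_j,i)\}.
\]
Each row and each column has at most $k$ positions $(j,i)$ with $d(o_j,i)<r$. The
remaining positions contribute at least $r\,\tau_k(A)$.
\end{proof}

The point of this choice is that $\Phi_v$ sees only $k$ columns of $A$. We
therefore pay $\kn A$, which is bounded for an RIP matrix, and not $\|A\|$, which
is at least $\sqrt{n/(2m)}$.

Any circuit can be made narrow by copying values along binary trees. We pick the
trees at random, so that the flow on them stays small.

\begin{lemma}\label{lem:narrow}
Suppose $A\ne0$ is computed by a circuit of size $S$ with $k$-sparse noise gain
$\nu_k$. Then $A$ is computed by a narrow circuit of size at most $9S$, whose
coefficients are the old ones and $1$, and in which
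\[
\sum_e\kn{M_e}\le13\sqrt{S(1+\nu_k)}\,\|A\|_F .
\]
\end{lemma}

\begin{proof}
Let $u$ be a node with $q_u\ge1$ outgoing wires, and let $Q$ be the power of two
with $q_u\le Q<2q_u$. Make $u$ the root of a complete binary tree with $Q$ leaves
and coefficients $1$. Move the tails of the old outgoing wires to distinct leaves,
uniformly at random. This adds at most $4q_u$ nodes. As $\sum_uq_u\le2S$, the new
size is at most $9S$.

The old wires keep their matrices $M_e$. For an old wire $e=(u,v)$ write
$M_e=\beta_ef_u$ with $\beta_e=c_eb_v$. Put $\beta_u=\sum\beta_e$ and
$V_u=\sum\|\beta_e\|^2$, both sums being over the old wires leaving $u$. A tree
wire with $t$ leaves below it has the matrix $(\sum_{e\in I}\beta_e)f_u$, where $I$
is the set of old wires attached to those leaves. We have
\[
\E\Bigl\|\sum_{e\in I}\beta_e\Bigr\|^2
=\frac tQV_u+\frac{t(t-1)}{Q(Q-1)}\bigl(\|\beta_u\|^2-V_u\bigr)
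\le\frac tQV_u+\frac{t^2}{Q^2}\|\beta_u\|^2 .
\]
There are $Q/t$ such wires for each $t=1,2,4,\dots,Q/2$. Hence the expected sum of
$\kn{M_e}$, over the tree at $u$ and the old wires leaving $u$, is at most
\[
\Bigl(\sqrt{q_uV_u}+\sum_t\bigl(\sqrt{QV_u/t}+\|\beta_u\|\bigr)\Bigr)\kn{f_u}
\le\sqrt{q_u}\,\bigl(6\sqrt{V_u}+2\|\beta_u\|\bigr)\kn{f_u}.
\]
Here we used $\sum_tt^{-1/2}<3.5$ and $\log_2Q\le2\sqrt{q_u}$.

By definition $\sum_uV_u\kn{f_u}^2=\nu_k\|A\|_F^2$. Also $\beta_uf_u=b_uf_u$ is
$A\mathbf e_i\mathbf e_i^T$ if $u$ is the input $i$, and otherwise is the sum of
$M_e$ over the at most two wires entering $u$. Therefore
$\sum_u\|\beta_u\|^2\kn{f_u}^2\le(1+2\nu_k)\|A\|_F^2$. By Cauchy-Schwarz, the
expected total is at most
\[
\sqrt{2S}\,\bigl(6\sqrt{\nu_k}+2\sqrt{1+2\nu_k}\bigr)\|A\|_F
\le13\sqrt{S(1+\nu_k)}\,\|A\|_F .
\]
Some outcome is no larger than the expectation.
\end{proof}

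\section{Size and Accuracy Lower Bound}\label{sec:stable}

In this section the coefficients are arbitrary.

\begin{theorem}\label{thm:stable}
Let $k\ge5$. Every circuit computing a matrix $A\neq0$ satisfies
\[
S(1+\nu_k)\ \ge\
\left(\frac{\lfloor\log_5k\rfloor\,\tau_k(A)}{13\,\kn A\,\|A\|_F}\right)^2 .
\]
\end{theorem}

\begin{proof}
Pass to the narrow circuit of Lemma~\ref{lem:narrow}, and insert the matrices of
Lemma~\ref{lem:potential} into \eqref{eq:flow}. By (c), the inner product
$\inprod{\Phi_u-\Phi_v,M_e}$ involves at most $k$ columns of the rank-one matrix
$M_e$, and has modulus at most $\kn A\kn{M_e}$. Together with (a) this gives
\[
\lfloor\log_5k\rfloor\,\tau_k(A)\le\kn A\sum_e\kn{M_e}
\le13\,\kn A\,\|A\|_F\sqrt{S(1+\nu_k)} . \qedhere
\]
\end{proof}

Lemma~\ref{lem:rip} now gives the following.

\begin{corollary}\label{cor:stable-rip}
If $k\ge5$ and $m\le n/4$, then every circuit computing a $k$-RIP matrix in
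$\R^{m\times n}$ has $S(1+\nu)\ge S(1+\nu_k)=\Omega(n\log^2k)$.
\end{corollary}

\begin{corollary}\label{cor:stable-jl}
Let $n$ be larger than an absolute constant, $n^2\le N\le2^n$, $\eps\le1/12$ and
$m_*=\eps^{-2}\log N\ge\log^2n$. There are $k=\Theta(\eps^{-1}\log N/\log n)$ and a
set $P\subset\R^n$ with $|P|\le N$ such that every circuit computing an $\eps$-JL
matrix for $P$ with at most $n/4$ rows has $S(1+\nu_k)=\Omega(n\log^2m_*)$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:jl} with $j=\lfloor\log N/\log(28n)\rfloor$. The resulting $k$
has the stated order, so $k=\Omega(\sqrt{m_*/\log n})=\Omega(m_*^{1/4})$. Now use
Corollary~\ref{cor:stable-rip}.
\end{proof}

\begin{remark}
Both corollaries are tight. Let $k\le m\le n/4$ with $m,n$ powers of two, and let
$A$ consist of $m$ rows of the Hadamard matrix, scaled to have entries
$\pm m^{-1/2}$. As in \cite{AL09}, $Ax$ can be computed in size $O(n\log m)$: apply
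the orthogonal Hadamard transform of order $m$ to each of $n/m$ blocks, and form
each output as a signed sum of one value per block.

Consider one of the $\log_2m$ butterfly layers. Its rows $f_v$ form an orthonormal
basis and $A=\sum_vb_vf_v$, so $\sum_v\|b_v\|^2=\|A\|_F^2=n$. Each of its gates has
two incoming wires with $c_e^2=1/2$, so the layer adds at most $1$ to $\nu_k$. The
final sums have at most $2n$ wires, each with $\kn{M_e}^2\le k/m\le1$. Thus
$\nu_k\le\log_2m+2$. If the final sums use balanced trees, then also
$\nu=O(\log n)$.

A random choice of $m=k\polylog n$ rows is $k$-RIP \cite{RV08}, which matches
Corollary~\ref{cor:stable-rip} for $\log n\le k\le n/\polylog n$. With random column
signs, $m=m_*\polylog n$ rows give an $\eps$-JL matrix \cite{KW11}, which matches
Corollary~\ref{cor:stable-jl} for $m_*\le n/\polylog n$.
\end{remark}

\section{Bounded Coefficient Lower Bound}\label{sec:bounded}

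In this section all coefficients have modulus at most $\Lambda$, where
$\Lambda\ge1$. The noise gain of such a circuit can be exponential in its size, so
Theorem~\ref{thm:stable} does not help directly. We first show that the flow
becomes small once a few input and output directions are discarded.

\subsection{Removing the amplified directions}

\begin{lemma}\label{lem:project}
Consider a narrow circuit of size $S'$, and let $0\le t<S'$ be an integer. There
are orthogonal projections $X$ on the input space and $Y$ on the output space, each
with kernel of dimension at most $t$, such that
\[
\sum_e\|YM_eX\|\le2\Lambda\sqrt{mn}\,(3\Lambda)^{2S'/(t+1)} .
\]
\end{lemma}

\begin{proof}
Let $L$ be the $S'\times S'$ matrix in which $L_{vu}$ is the sum of the coefficients
of the wires from $u$ to $v$, and let $T=I-L$. Each row and each column of $L$ has
$\ell_1$ norm at most $2\Lambda$, so $\|T\|\le3\Lambda$. In a topological order $T$
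is triangular with unit diagonal, so $\det T=1$. Thus the singular values
$\sigma_1\ge\sigma_2\ge\cdots$ of $T^{-1}$ are all at least $1/(3\Lambda)$ and have
product $1$. It follows that
\[
\sigma_{t+1}^{\,t+1}\le\sigma_1\cdots\sigma_{t+1}\le(3\Lambda)^{S'},
\qquad\text{so}\qquad\sigma_{t+1}\le K:=(3\Lambda)^{S'/(t+1)} .
\]

Let $F$ be the matrix with rows $f_v$, and $G$ the matrix with columns $b_v$. Then
$F$ consists of the columns of $T^{-1}$ indexed by the inputs, and $G$ consists of
the rows of $T^{-1}$ indexed by the outputs. So each of $F,G$ has at most $t$
singular values above $K$. Projecting away the corresponding right singular vectors
of $F$ and left singular vectors of $G$ gives $X,Y$ with $\|FX\|\le K$ and
$\|YG\|\le K$. Every node is the head of at most two wires and the tail of at most
two wires. By Cauchy-Schwarz,
\[
\sum_e\|YM_eX\|\le\Lambda\sum_{e=(u,v)}\|Yb_v\|\,\|f_uX\|
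\le2\Lambda\|YG\|_F\|FX\|_F\le2\Lambda K^2\sqrt{mn}. \qedhere
\]
\end{proof}

\begin{theorem}\label{thm:bounded}
Let $A$ be an $m\times n$ matrix and $k\ge5$. Write $r=\lfloor\log_5k\rfloor$,
$D=\kn A$ and $\tau=\tau_k(A)$, and assume $\tau>0$. Every circuit computing $A$
with coefficients of modulus at most $\Lambda$ has size
\[
S\ \ge\ \frac{\theta}{20\log(3\Lambda)}\,\log\frac{r\tau}{D\sqrt{mn}},
\qquad\text{where}\quad
\theta=\frac{\tau^2}{64\max\{m,n\}\,D^2\|A\|^2}.
\]
\end{theorem}

\begin{proof}
Since $\tau\le\|A\|_F^2\le nD^2\le nD\|A\|$, we have $\theta\le n/64<S$. By
Lemma~\ref{lem:narrow} we may pass to a narrow circuit of size $S'\le9S$ with the
same bound on the coefficients. Take $X,Y$ from Lemma~\ref{lem:project} with
$t=\lfloor\theta\rfloor$, and take $\Phi_v$ from Lemma~\ref{lem:potential}. Apply
Lemma~\ref{lem:flow} to the matrices $Y\Phi_vX$. As $X$ and $Y$ are self-adjoint,
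the result is
\begin{equation}\label{eq:projected}
\sum_i\inprod{\Phi_i,YA\mathbf e_i\mathbf e_i^TX}
-\sum_j\inprod{\Phi_{o_j},Y\mathbf e_j\mathbf e_j^TAX}
=\sum_{e=(u,v)}\inprod{\Phi_u-\Phi_v,YM_eX}.
\end{equation}

We compare the left side with that of \eqref{eq:flow}. For a column $p$ and a row
$q$ we have $pq-YpqX=(I-Y)pq+Ypq(I-X)$. So by Lemma~\ref{lem:potential}(b),
\[
|\inprod{\Phi_v,pq-YpqX}|\le rD\bigl(\|(I-Y)p\|\,\|q\|+\|p\|\,\|q(I-X)\|\bigr).
\]
Sum this over the inputs, with $p=A\mathbf e_i$ and $q=\mathbf e_i^T$. The
projections $I-X$ and $I-Y$ have rank at most $t$, so Cauchy-Schwarz bounds the sum by
\[
rD\bigl(\sqrt n\,\|(I-Y)A\|_F+\|A\|_F\|I-X\|_F\bigr)\le2rD\|A\|\sqrt{nt}.
\]
The sum over the outputs, with $p=\mathbf e_j$ and $q=\mathbf e_j^TA$, is at most
\[
rD\bigl(\|I-Y\|_F\|A\|_F+\sqrt m\,\|A(I-X)\|_F\bigr)\le2rD\|A\|\sqrt{mt}.
\]
Since $t\le\theta$, the two errors add up to at most $r\tau/2$. By
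Lemma~\ref{lem:potential}(a), the left side of \eqref{eq:projected} therefore has
modulus at least $r\tau/2$.

On the right side, each $YM_eX$ has rank at most one. By
Lemma~\ref{lem:potential}(c), Lemma~\ref{lem:project} and $t+1>\theta$,
\[
\frac{r\tau}2\le D\sum_e\|YM_eX\|\le2D\Lambda\sqrt{mn}\,(3\Lambda)^{18S/\theta}.
\]
Finally $4\Lambda\le(3\Lambda)^2\le(3\Lambda)^{2S/\theta}$. Hence
$r\tau/(D\sqrt{mn})\le(3\Lambda)^{20S/\theta}$, and we take logarithms.
\end{proof}

\subsection{Consequences}

For the rest of the section $\Lambda$ is a constant. For growing $\Lambda$ each
bound below is divided by $\log(3\Lambda)$.

\begin{corollary}\label{cor:bounded-rip}
Let $A\in\R^{m\times n}$ be $k$-RIP, with $m\le n/4$ and $k$ larger than an
absolute constant. Every bounded-coefficient circuit for $A$ has size
$\Omega(n\|A\|^{-2}\log\log k)$. This is always $\Omega(k\log\log k)$, and it is
$\Omega(m\log\log k)$ if the rows of $A$ are orthogonal and of equal length.
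\end{corollary}

\begin{proof}
Lemma~\ref{lem:rip} gives $\theta=\Omega(n/\|A\|^2)$ and
$r\tau/(D\sqrt{mn})\ge r/5$ in Theorem~\ref{thm:bounded}. It also gives
$\|A\|^2\le3n/k$. In the last case $\|A\|^2=\|A\|_F^2/m\le3n/(2m)$.
\end{proof}

In particular, if $k=\Omega(n)$ and $A$ is written as a product of any number of
matrices with bounded entries, then the factors have $\Omega(n\log\log n)$ non-zero
entries in total.

\begin{corollary}\label{cor:bounded-jl}
Fix $\gamma>0$. For large $n$ there is a set of at most $2^{\gamma n}$ points in
$\R^n$ such that every bounded-coefficient circuit computing a $(1/12)$-JL matrix
for it with at most $n/4$ rows has size $\Omega(n\log\log n)$.
\end{corollary}

\begin{proof}
Choose $0<c<1$ with $(28/c)^c<2^\gamma$. Apply Lemma~\ref{lem:jl} with
$j=\lfloor cn\rfloor$, and then Corollary~\ref{cor:bounded-rip}.
\end{proof}

For small $\gamma$ such matrices exist, by the JL lemma.

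\begin{corollary}\label{cor:kashin}
Fix $c,C>0$. Let $A\in\R^{m\times n}$ with $m\le Cn$, and suppose that
$\|Ax\|_2\le\|x\|_2$ and $\|Ax\|_1\ge c\sqrt m\,\|x\|_2$ for all $x$. Every
bounded-coefficient circuit for $A$ has size $\Omega(n\log\log n)$.
\end{corollary}

\begin{proof}
The map is injective, so $m\ge n$. Let $k=\lfloor c^2m/4\rfloor$. Any $k$ entries
of a column have $\ell_1$ norm at most $\sqrt k\le c\sqrt m/2$. The other entries
of that column thus have $\ell_1$ norm at least $c\sqrt m/2$, and $\ell_2$ norm at
least $c/2$. So $\tau_k(A)\ge c^2n/4$ and $\kn A\le\|A\|\le1$, and
Theorem~\ref{thm:bounded} applies.
\end{proof}

\begin{corollary}\label{cor:fourier}
Let $U$ be an $n\times n$ unitary matrix whose entries have modulus at most $\mu$,
where $\mu$ is smaller than an absolute constant. If $\|A-U\|\le1/2$, then every
bounded-coefficient circuit for $A$ has size $\Omega(n\log\log(1/\mu))$. For the
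unitary Fourier and Hadamard matrices this is $\Omega(n\log\log n)$.
\end{corollary}

\begin{proof}
Let $k=\lfloor1/(2\mu^2)\rfloor$. Then $\tau_k(U)\ge n(1-k\mu^2)\ge n/2$. Since
$\|A-U\|_F\le\sqrt n/2$, the triangle inequality gives
$\sqrt{\tau_k(A)}\ge\sqrt{n/2}-\sqrt n/2\ge\sqrt n/5$. Also
$\kn A\le\|A\|\le3/2$. Apply Theorem~\ref{thm:bounded}.
\end{proof}

\section{A JL Transform with $(2+o(1))n$ Gates}\label{sec:upper}

We now show that the noise gain cannot be deleted from
Corollary~\ref{cor:stable-rip}, and that $k\log\log k$ cannot be replaced by
$n\log\log k$ in Corollary~\ref{cor:bounded-rip}. The idea is to make each column
the difference of two long, nearly equal vectors, and to share these vectors among
many columns. The sharing pattern is the $\mathbb Z_2$-homology cover of a graph of
large girth, which was used for metric embeddings in \cite{AGS12,Ost12}.

\begin{lemma}\label{lem:gadget}
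Fix $0<\eta<1$. For every large $\ell$ there are $n_0=2^{(1+o(1))\ell}$,
$m_0=O(\eta^{-4}\log n_0)$ and $A_0\in\R^{m_0\times n_0}$ such that all entries of
$A_0^TA_0-I$ lie in $[-\eta,\eta]$, and $A_0$ is computed by $(2+o(1))n_0$ gates
with coefficients in $[-1,1]$.
\end{lemma}

\begin{proof}
Let $p=\eta/2$, and fix $g\ge3$ with $(1-\eta)^{g-1}\le\eta/2$. For every large $a$
there is a graph with $a$ vertices, girth at least $g$, and at least
$q=\lceil a^{1+1/g}\rceil$ edges \cite{Erd59}. (Take a random graph with edge
probability $5a^{1/g-1}$ and delete an edge from each shorter cycle.) By adding
bridges and then deleting edges that lie on cycles, we make it connected with
exactly $q$ edges. Choose $a$ so that $q=(1+o(1))\ell$, and orient the edges
arbitrarily.

Let $Z\subseteq\F_2^q$ be the cycle space. It has dimension $q-a+1$, and its
non-zero elements have weight at least $g$. For a vertex $u$, let $\pi_u\in\F_2^q$
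be the edge set of a path from a fixed root to $u$, and let $Z_u=\pi_u+Z$. If
$e=(u,u')$ is an edge and $v\in Z_u$, then $v+1_e\in Z_{u'}$.

The columns of $A_0$ are indexed by the pairs $(e,v)$ with $e=(u,u')$ and
$v\in Z_u$, so $n_0=q|Z|=2^{(1+o(1))\ell}$. The rows are indexed by independent
random vectors $\chi\in\{0,1\}^q$, whose coordinates are independent and equal $1$
with probability $p$. Set
\[
(A_0)_{\chi,(e,v)}=\frac{(-1)^{\chi\cdot v}-(-1)^{\chi\cdot(v+1_e)}}{2\sqrt{pm_0}}
=\frac{\chi_e\,(-1)^{\chi\cdot v}}{\sqrt{pm_0}} .
\]
The inner product of the columns $(e,v)$ and $(e',v')$ is an average of $m_0$
independent copies of $p^{-1}\chi_e\chi_{e'}(-1)^{\chi\cdot(v+v')}$. Its mean is $1$
if the two columns are the same. If $e\ne e'$, the mean has modulus at most $p$. If
$e=e'$ and $v\ne v'$, then $v+v'$ is a non-zero element of $Z$, so the mean has
modulus at most $(1-2p)^{g-1}\le\eta/2$. Take $m_0$ to be a power of two of order
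$\eta^{-4}\log n_0$, with a large enough constant. By Hoeffding's inequality and a
union bound, there is a choice of rows for which every inner product is within
$\eta/2$ of its mean.

To compute $A_0x$, keep a value $w_{u,v}$ for each vertex $u$ and each $v\in Z_u$.
For each column $(e,v)$ with $e=(u,u')$, add $x_{e,v}$ to $w_{u,v}$ and subtract it
from $w_{u',v+1_e}$. This takes at most $2n_0$ gates, and
\[
(A_0x)_\chi=\frac1{2\sqrt{pm_0}}\sum_u\sum_{v\in Z_u}(-1)^{\chi\cdot v}w_{u,v}.
\]
Since $m_0=O(q)$, for large $a$ there is a subspace $Z'\subseteq Z$ with $m_0$
elements. Split every $Z_u$ into cosets of $Z'$. One Hadamard transform of order
$m_0$ on a coset yields, up to sign, the contribution of that coset to each of the
$m_0$ outputs. So the remaining work takes $O(a|Z|\log m_0)$ gates. This is
$O(n_0a^{-1/g}\log a)=o(n_0)$.
\end{proof}

By Gershgorin's theorem $A_0$ is $k$-RIP for $k\le1/(2\eta)$, which already proves
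the two claims above. The same matrices handle arbitrary point sets.

\begin{theorem}\label{thm:upper}
Fix $0<\eps<1$ and an integer $C\ge1$. For large $n$ there is a distribution over
$m\times n$ matrices $A$ with $m=O(C\eps^{-2}\log n)$ such that
$\Pr(|\|Ax\|_2^2-1|>\eps)\le n^{-C}$ for every unit vector $x$. Every matrix in its
support is computed by $(2+o(1))n$ gates with coefficients in $[-1,1]$.
\end{theorem}

\begin{proof}
Let $h=2C+1$ and $\eta=\eps/(6h+6)$. Take $A_0$ from Lemma~\ref{lem:gadget} with
$n^{0.01}\le n_0\le n^{0.1}$. Pad $x$ with fewer than $n_0$ zeroes so that $n_0$
divides its length. Multiply the coordinates by independent random signs $\xi_i$,
permute them uniformly at random, and apply $A_0$ to each block of $n_0$
coordinates. Call the concatenated result $Bx$. The signs can be absorbed into the
coefficients, so this takes $(2+o(1))n$ gates. We have
\[
\|Bx\|_2^2-1=\sum_{i,j}\xi_i\xi_jx_ix_jE_{ij},
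\]
where $E$ depends only on the permutation, $|E_{ij}|\le\eta$, and $E_{ij}=0$ unless
$i$ and $j$ land in the same block. The diagonal terms contribute at most $\eta$ in
modulus.

Call $i$ \emph{heavy} if $|x_i|>n^{-0.1}$. There are at most $n^{0.2}$ heavy
indices. Place them one at a time. Each lands in a block that already holds a heavy
index with conditional probability at most $2n^{-0.7}$. So this happens $h$ or more
times with probability at most $(2n^{-0.5})^h=o(n^{-C})$. Otherwise at most $2h$
heavy indices share a block with another one, and the off-diagonal terms with both
indices heavy contribute at most $2h\eta$.

For every permutation, the coefficients $x_ix_jE_{ij}$ of the remaining terms have
squares summing to at most $2n_0n^{-0.2}\le2n^{-0.1}$. By the Hanson-Wright
inequality \cite{RV13}, a quadratic form in independent signs, with zero diagonal
and Frobenius norm at most $\phi\le\eta$, exceeds $\eta$ in modulus with
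probability at most $2e^{-c\eta/\phi}$ for an absolute constant $c>0$. Here this is
$o(n^{-C})$. Thus $|\|Bx\|_2^2-1|\le(2h+2)\eta=\eps/3$ with probability
$1-o(n^{-C})$.

The vector $Bx$ has $O(n^{0.99}\log n)$ coordinates. Finally, apply a dense matrix
with independent entries $\pm m^{-1/2}$. With $m=O(C\eps^{-2}\log n)$ rows it
preserves the squared norm up to $1\pm\eps/3$, except with probability $n^{-C}/2$
\cite{Ach03}. It takes $o(n)$ gates.
\end{proof}

\section{Future Directions}\label{sec:future}

We have not proved a lower bound for circuits that have both large coefficients and
large noise gain. For the matrices of Corollary~\ref{cor:fourier}, that would mean a
superlinear lower bound for unrestricted linear circuits.

For bounded coefficients, we do not know whether $n\log\log n$ is the right order.
The second logarithm is lost in Lemma~\ref{lem:project}, where a circuit of size
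$Cn$ is allowed to amplify most directions by $2^{O(C)}$. Circuits can really do
this, for instance by adding a large multiple of the input and later subtracting it.
A better bound would have to recognize that such a flow carries nothing to the
outputs.

The most interesting case for algorithms lies between
Corollary~\ref{cor:bounded-rip} and Theorem~\ref{thm:upper}. Is there an RIP matrix
of order $n^{0.1}$ with $n^{0.2}$ rows and a circuit of size $O(n)$? By
Corollary~\ref{cor:stable-rip} it would have noise gain $\Omega(\log^2n)$. The
construction of Section~\ref{sec:upper} cannot reach this order. Its columns are the
edges of a graph of large average degree, and a cycle of length $O(\log n)$ in that
graph is a linear dependency among them.

\begin{thebibliography}{HKLNS23}

\bibitem[Ach03]{Ach03} D.~Achlioptas. Database-friendly random projections:
Johnson-Lindenstrauss with binary coins. \emph{J. Comput. Syst. Sci.}, 66(4), 2003.

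\bibitem[AFKL19]{AFKL19} P.~Afshani, C.~B. Freksen, L.~Kamma, and K.~G. Larsen.
Lower bounds for multiplication via network coding. In \emph{ICALP}, 2019.

\bibitem[Ail13]{Ail13} N.~Ailon. A lower bound for Fourier transform computation in
a linear model over $2\times2$ unitary gates using matrix entropy. \emph{Chicago J.
Theor. Comput. Sci.}, 2013.

\bibitem[Ail15]{Ail15} N.~Ailon. Tighter Fourier transform lower bounds. In
\emph{ICALP}, 2015.

\bibitem[Ail16]{Ail16} N.~Ailon. An $\Omega((n\log n)/R)$ lower bound for Fourier
transform computation in the $R$-well conditioned model. \emph{ACM Trans. Comput.
Theory}, 8(1), 2016.

\bibitem[AC09]{AC09} N.~Ailon and B.~Chazelle. The fast Johnson-Lindenstrauss
transform and approximate nearest neighbors. \emph{SIAM J. Comput.}, 39(1), 2009.

\bibitem[AL09]{AL09} N.~Ailon and E.~Liberty. Fast dimension reduction using
Rademacher series on dual BCH codes. \emph{Discrete Comput. Geom.}, 42(4), 2009.

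\bibitem[AG\v{S}12]{AGS12} G.~Arzhantseva, E.~Guentner, and J.~\v{S}pakula. Coarse
non-amenability and coarse embeddings. \emph{Geom. Funct. Anal.}, 22, 2012.

\bibitem[BDDW08]{BDDW08} R.~Baraniuk, M.~Davenport, R.~DeVore, and M.~Wakin. A simple
proof of the restricted isometry property for random matrices. \emph{Constr.
Approx.}, 28, 2008.

\bibitem[CT05]{CT05} E.~J. Cand\`es and T.~Tao. Decoding by linear programming.
\emph{IEEE Trans. Inf. Theory}, 51(12), 2005.

\bibitem[Cha98]{Cha98} B.~Chazelle. A spectral approach to lower bounds with
applications to geometric searching. \emph{SIAM J. Comput.}, 27(2), 1998.

\bibitem[Erd59]{Erd59} P.~Erd\H{o}s. Graph theory and probability. \emph{Canad. J.
Math.}, 11, 1959.

\bibitem[FHL23]{FHL23} O.~N. Fandina, M.~M. H{\o}gsgaard, and K.~G. Larsen. Barriers
for faster dimensionality reduction. In \emph{STACS}, 2023.

\bibitem[HKLNS23]{HKLNS23} M.~M. H{\o}gsgaard, L.~Kamma, K.~G. Larsen, J.~Nelson, and
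C.~Schwiegelshohn. Sparse dimensionality reduction revisited. arXiv:2302.06165, 2023.

\bibitem[Jai26]{Jai26} V.~Jain. The sharp dimension bound in the
Johnson-Lindenstrauss lemma. arXiv:2608.13782, 2026.

\bibitem[JPSSS22]{JPSSS22} V.~Jain, N.~S. Pillai, A.~Sah, M.~Sawhney, and A.~Smith.
Fast and memory-optimal dimension reduction using Kac's walk. \emph{Ann. Appl.
Probab.}, 32(5), 2022.

\bibitem[JL84]{JL84} W.~B. Johnson and J.~Lindenstrauss. Extensions of Lipschitz
mappings into a Hilbert space. \emph{Contemp. Math.}, 26, 1984.

\bibitem[Ka\v{s}77]{Kas77} B.~S. Ka\v{s}in. The widths of certain finite-dimensional
sets and classes of smooth functions. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 41(2),
1977.

\bibitem[KN14]{KN14} D.~M. Kane and J.~Nelson. Sparser Johnson-Lindenstrauss
transforms. \emph{J. ACM}, 61(1), 2014.

\bibitem[KW11]{KW11} F.~Krahmer and R.~Ward. New and improved Johnson-Lindenstrauss
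embeddings via the restricted isometry property. \emph{SIAM J. Math. Anal.}, 43(3),
2011.

\bibitem[LN17]{LN17} K.~G. Larsen and J.~Nelson. Optimality of the
Johnson-Lindenstrauss lemma. In \emph{FOCS}, 2017.

\bibitem[LR99]{LR99} T.~Leighton and S.~Rao. Multicommodity max-flow min-cut theorems
and their use in designing approximation algorithms. \emph{J. ACM}, 46(6), 1999.

\bibitem[LZ09]{LZ09} E.~Liberty and S.~W. Zucker. The Mailman algorithm: a note on
matrix-vector multiplication. \emph{Inf. Process. Lett.}, 109(3), 2009.

\bibitem[Mor73]{Mor73} J.~Morgenstern. Note on a lower bound on the linear complexity
of the fast Fourier transform. \emph{J. ACM}, 20(2), 1973.

\bibitem[NN13]{NN13} J.~Nelson and H.~L. Nguyen. Sparsity lower bounds for
dimensionality reducing maps. In \emph{STOC}, 2013.

\bibitem[Ope26]{Ope26} OpenAI. An explicit power saving for the exact discrete Fourier
transform. Preprint, \url{https://github.com/openai/math}, September 2026.

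\bibitem[Ost12]{Ost12} M.~I. Ostrovskii. Low-distortion embeddings of graphs with
large girth. \emph{J. Funct. Anal.}, 262(8), 2012.

\bibitem[RV08]{RV08} M.~Rudelson and R.~Vershynin. On sparse reconstruction from
Fourier and Gaussian measurements. \emph{Comm. Pure Appl. Math.}, 61(8), 2008.

\bibitem[RV13]{RV13} M.~Rudelson and R.~Vershynin. Hanson-Wright inequality and
sub-gaussian concentration. \emph{Electron. Commun. Probab.}, 18, 2013.

\bibitem[Spi96]{Spi96} D.~A. Spielman. Linear-time encodable and decodable
error-correcting codes. \emph{IEEE Trans. Inf. Theory}, 42(6), 1996.

\bibitem[Tom26]{Tom26} T.~S. Tomar. Lower bounds for inner product and Kronecker
powers: composite moduli, threshold gates, and linear circuits of every depth.
arXiv:2612.00720, 2026.

\end{thebibliography}

\end{document}
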